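\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,fullpage}
\numberwithin{equation}{section}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{ex}[lem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Per}{\operatorname{Per}}

\begin{document}

\title[On sharp Hardy--Sobolev inequalities]{On sharp Hardy--Sobolev inequalities in arbitrary open sets and Caffarelli--Kohn--Nirenberg symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Between Hardy's inequality and the Hardy--Morrey inequality lies the family
$$
\lambda\biggl\|\frac{u}{d_\Omega^{\,n/q+1-n/p}}\biggr\|_{q}^p\le \int_\Omega |Du|^p\,dx\,,\qquad n<p<q<\infty\,,
$$
which holds in every open set $\Omega\subsetneq\R^n$. For $q$ in an explicit interval above $p$, we compute the best constant that is valid for all $\Omega$. It is the constant of the punctured space. In the punctured space we also determine exactly when the extremals are radial. This second result covers the Caffarelli--Kohn--Nirenberg inequalities for every $p>1$ and $n\ge2$, and so extends the theorem of Dolbeault, Esteban and Loss beyond $p=2$. Both results come from isoperimetric inequalities with two weights.
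\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

Let $n\ge2$, let $\Omega\subsetneq\R^n$ be open and nonempty, and let $d_\Omega$ be the distance to its complement. Given $1<p<q<\infty$ and $\sigma>0$, we study the scale invariant inequality
\begin{equation}\label{eq:main}
\lambda\biggl(\int_\Omega\frac{|u|^q}{d_\Omega^{\,n+q\sigma}}\,dx\biggr)^{p/q}\le\int_\Omega|Du|^p\,d_\Omega^{\,p-n-p\sigma}\,dx\,,\qquad u\in C_c^\infty(\Omega)\,.
\end{equation}
Its best constant is denoted by $\lambda_{p,q,\sigma}(\Omega)$. An \emph{extremal} is a nonzero function which gives equality and belongs to the completion of $C_c^\infty(\Omega)$ with respect to the right-hand side.

Two cases are of particular interest. If $p>n$ and $\sigma=1-n/p$, the gradient carries no weight. Then \eqref{eq:main} connects Hardy's inequality ($q=p$) with the Hardy--Morrey inequality ($q=\infty$) studied by Hynd, Larson and Lindgren \cite{HLL}. At both endpoints the punctured space has the smallest constant among all open sets. If instead $\Omega=\R^n\setminus\{0\}$, the inversion $x\mapsto x/|x|^2$ turns \eqref{eq:main} into the Caffarelli--Kohn--Nirenberg inequality \cite{CKN}
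\begin{equation}\label{eq:ckn}
\lambda\,\bigl\||x|^{-\beta}u\bigr\|_q^p\le\bigl\||x|^{-\alpha}Du\bigr\|_p^p\,,\qquad \alpha=\frac{n-p}{p}-\sigma\,,\quad\beta=\frac nq-\sigma\,.
\end{equation}

We consider two questions:
\begin{enumerate}
\item What is the best constant in \eqref{eq:main} that works for every open set?
\item When are the extremals in the punctured space radial?
\end{enumerate}

\subsection{Main results}
The answers are expressed through the parameters
\begin{equation}\label{eq:param}
a=\sigma\Bigl(q+1-\frac qp\Bigr)\,,\qquad\kappa=\sigma\Bigl(\frac qp-1\Bigr)\,,\qquad N=\frac{a+\kappa}{\kappa}=\frac{pq}{q-p}\,.
\end{equation}
We always assume $N>n$. This says that $q$ is below the Sobolev exponent, and it is automatic for $p\ge n$. Let $\omega$ be the area of $\Sph^{n-1}$. Among radial functions on $\R^n\setminus\{0\}$, the best constant in \eqref{eq:main} is
\begin{equation}\label{eq:S}
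S=N\kappa^{p}\Bigl(\frac{N-p}{p-1}\Bigr)^{p-1}\biggl(\frac{\omega}{\kappa}\,\frac{\Gamma(N/p)\,\Gamma(N+1-N/p)}{\Gamma(N+1)}\biggr)^{p/N},
\end{equation}
and it is attained by
$$
U(x)=\bigl(1+|x|^{-\kappa p/(p-1)}\bigr)^{-p/(q-p)}\,.
$$

Our first theorem shows that this constant works in every open set.

\begin{mainthm}\label{thm:A}
Assume that
\begin{equation}\label{eq:rangeA}
a\le n-1\qquad\text{or}\qquad a\kappa\le\Bigl(1-\frac1n\Bigr)^2(n-1)\,.
\end{equation}
Then for every open $\Omega\subsetneq\R^n$,
$$
\lambda_{p,q,\sigma}(\Omega)\ge\lambda_{p,q,\sigma}(\R^n\setminus\{0\})=S\,.
$$
\end{mainthm}

For fixed $p$ and $\sigma$, the product $a\kappa$ increases with $q$ and vanishes at $q=p$. Thus \eqref{eq:rangeA} always holds on a nontrivial interval $p<q\le q_1$. The next theorem shows that some restriction on $q$ is necessary, and it identifies the exact restriction in the punctured space.

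\begin{mainthm}\label{thm:B}
The equality $\lambda_{p,q,\sigma}(\R^n\setminus\{0\})=S$ holds if and only if
\begin{equation}\label{eq:FS}
a\kappa\le n-1\,.
\end{equation}
In this case the extremals are exactly the functions $cU(tx)$ with $c\neq0$ and $t>0$.
\end{mainthm}

Condition \eqref{eq:FS} is the condition for $U$ to be stable under perturbation by first spherical harmonics. So for every $p>1$, symmetry breaking in \eqref{eq:ckn} occurs only through linear instability.

We derive both theorems from inequalities for sets. From here until Section~\ref{sec:proof}, only $a$ and $\kappa$ matter. They may be any positive numbers with $N>n$, and we write
$$
k=n-1\,,\qquad b=a+\kappa\,,\qquad\vartheta=\frac ab=1-\frac1N\,.
$$
Note that $N>n$ is equivalent to $a>k\kappa$. For a positive continuous function $\rho$ and a set $E$ of locally finite perimeter in $\Omega$, let
$$
P_\rho(E)=\int_{\Omega\cap\partial^*E}\rho^{-k-a}\,d\mathcal H^{k}\,,\qquad V_\rho(E)=\int_E\rho^{-n-b}\,dx\,.
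$$

\begin{mainthm}\label{thm:C}
The inequality
\begin{equation}\label{eq:iso}
P_{d_\Omega}(E)\ge\omega^{1-\vartheta}\bigl(b\,V_{d_\Omega}(E)\bigr)^{\vartheta}
\end{equation}
holds in each of the following situations.
\begin{enumerate}
\item Condition \eqref{eq:rangeA} holds, $\Omega\subsetneq\R^n$ is any open set, and $E\Subset\Omega$.
\item Condition \eqref{eq:FS} holds, $\Omega=\R^n\setminus\{0\}$, and $0<V_{d_\Omega}(E)<\infty$. Here equality holds exactly when $E=\{|x|>R\}$, up to a null set, for some $R>0$.
\end{enumerate}
\end{mainthm}

The tool behind part (1) is a sharp inequality on hypersurfaces. Below, $\nabla$ is the tangential gradient and $H$ is the sum of the principal curvatures.

\begin{mainthm}\label{thm:D}
Let $\Sigma\subset\R^{k+1}$ be a smooth oriented hypersurface without boundary, not necessarily closed or complete. Let $g$ be a smooth positive function on $\Sigma$. If some compactly supported Lipschitz function $\zeta$ on $\Sigma$ satisfies
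\begin{equation}\label{eq:hypD}
\int_\Sigma\frac{4|\nabla\zeta|^2+H^2\zeta^2}{k^2g}<\int_\Sigma g\,\zeta^2\,,
\end{equation}
then $\int_\Sigma g^k\ge\omega$.
\end{mainthm}

\noindent Constant functions on a sphere show that $\omega$ cannot be increased.

\subsection{Related results}
Suppose first that $p>n$ and $\sigma=1-n/p$. Hardy's inequality holds in every open set with the sharp constant $\sigma^p$; see Avkhadiev \cite{Avk}. This is the limit of \eqref{eq:S} as $q\to p$. For $q=\infty$, the best universal constant is $C_{n,p}^{-p}$, where $C_{n,p}$ is the sharp constant in Morrey's inequality \cite[Theorem A]{HLL}. Brasco, Prinari and Zagati \cite{BPZ} obtained the intermediate inequalities by interpolating between the endpoints. We know of no earlier sharp constant for arbitrary open sets with $p<q<\infty$.

For \eqref{eq:ckn} with $p=2$, symmetry breaking was discovered by Catrina and Wang \cite{CW}. Felli and Schneider \cite{FS} located the threshold of linear instability, and Dolbeault, Esteban and Loss \cite{DEL} proved symmetry up to that threshold. For general $p$, the necessity of \eqref{eq:FS} is due to Caldiroli and Musina \cite{CM}; we include the short computation. Symmetry in parts of the stable range was proved by Horiuchi \cite{Hor}, by Alvino, Brock, Chiacchio, Mercaldo and Posteraro \cite{ABCMP}, and by Ciraolo and Corso \cite{CC}.

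After inversion, Theorem~\ref{thm:C}(2) says that centered balls minimize $\int_{\partial E}|x|^{a-k}$ for given $\int_E|x|^{b-n}$ whenever they are stable. This problem was studied in \cite{DHHT} for the plane and in \cite{ABCMP} for all dimensions. The latter paper also uses it to treat \eqref{eq:ckn}. The planar case was settled by McGillivray \cite{McG}. We include that case for completeness, but our contribution to Theorem~\ref{thm:B} concerns $n\ge3$ and $p\ne2$.

\subsection{Outline of the strategy}
In Section~\ref{sec:prelim} we take the complement of $\Omega$ to be finite, smooth the distance, and construct sets which are nearly optimal in \eqref{eq:iso}. Their boundaries satisfy a prescribed mean curvature equation. We then use this equation in two ways.

For general $\Omega$, we bound the weighted area of the boundary from below in terms of its mean curvature. This way of proving an isoperimetric inequality follows Kleiner \cite{Kle}. The lower bound comes from Theorem~\ref{thm:D}, which we prove by Brendle's version of the Alexandrov--Bakelman--Pucci method \cite{Bre1,Bre2}. The density used in that proof was suggested by the Gagliardo--Nirenberg inequalities of Del Pino and Dolbeault \cite{DD} and their proof by mass transport \cite{CNV}.

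In the punctured space, we symmetrize and follow the generating curve of an optimal set, as Chambers did for log-convex densities \cite{Cha}. The new ingredient is an identity for the difference of the principal curvatures (Lemma~\ref{lem:identity}). One term in this identity vanishes exactly when $a\kappa=n-1$. What remains yields a monotone quantity which prevents a nonradial curve from closing.

\section{Preliminaries}\label{sec:prelim}

In this section $K$ is a set of $J$ points, $1\le J<\infty$, and $\Omega=\R^n\setminus K$. We fix $L\ge n+b$ and put
$$
\rho(x)=\Bigl(\sum_{y\in K}|x-y|^{-L}\Bigr)^{-1/L}\,.
$$
This function is smooth in $\Omega$, and it equals $|x|$ if $K=\{0\}$. We abbreviate $P=P_\rho$ and $V=V_\rho$. A set $E$ is \emph{admissible} if $P(E)<\infty$ and $0<V(E)<\infty$. Its outward normal is denoted by $\nu$, and we write
$$
\Theta=-D\rho\cdot\nu\,.
$$

\subsection{The smoothed distance}

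\begin{lem}\label{lem:rho}
We have $J^{-1/L}d_\Omega\le\rho\le d_\Omega$ and $|D\rho|\le1$. Moreover, for $0<c\le b$,
\begin{equation}\label{eq:div}
-\dv(\rho^{-k-c}D\rho)\ge c\,J^{-2/L}\rho^{-n-c}\,.
\end{equation}
\end{lem}

\begin{proof}
The first claim is immediate. The numbers $\pi_y=(\rho/|x-y|)^L$ sum to one, and $|D\rho|\le\sum_y\pi_y^{1+1/L}\le1$.

Let $\beta=n-2+c$. Then $\rho^{-\beta}$ is the $\ell^{L/\beta}$ norm of the family $(|x-y|^{-\beta})_{y\in K}$, and $\Delta|x-y|^{-\beta}=\beta c|x-y|^{-\beta-2}$. Since the norm is convex,
$$
\Delta\rho^{-\beta}\ge\beta c\,\rho^{-\beta}\sum_y\frac{\pi_y}{|x-y|^2}=\beta c\,\rho^{-\beta-2}\sum_y\pi_y^{1+2/L}\ge\beta c\,J^{-2/L}\rho^{-\beta-2}\,.
$$
Dividing by $\beta$ gives \eqref{eq:div}.
\end{proof}

We fix cutoff functions $\chi_i\in C_c^\infty(\Omega)$ with $0\le\chi_i\le1$, $|D\chi_i|\le C/\rho$, and $\chi_i=1$ where $1/i\le\rho\le i$.

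\begin{lem}\label{lem:rough}
Let $E$ be admissible.
\begin{enumerate}
\item The inequality
\begin{equation}\label{eq:bulk}
\int_{\partial^*E}\rho^{-k-c}\,\Theta\ge c\,J^{-2/L}\int_E\rho^{-n-c}\,dx
\end{equation}
holds for $c=a$. It holds for $c=b$ if $E$ has positive distance from $K$.
\item For a constant $C$ independent of $E$ and of $r>0$, we have $V(E)^\vartheta\le CP(E)$ and
\begin{equation}\label{eq:tails}
V(E\cap\{\rho<r\})\le Cr^{a/k-\kappa}P(E)^{n/k},\qquad V(E\cap\{\rho>r\})\le Cr^{-\kappa}P(E)\,.
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
The integral on the right of \eqref{eq:bulk} is finite, because $V(E)<\infty$ and $\rho$ is comparable to $|x|$ at infinity. Apply the divergence theorem to $-\chi_i\rho^{-k-c}D\rho$. The term containing $D\chi_i$ tends to zero by dominated convergence. The boundary integrand is dominated by a multiple of $\rho^{-k-a}$. So (1) follows from \eqref{eq:div}.

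In particular, $\int_E\rho^{-n-a}\le CP(E)$. The Sobolev inequality for the $BV$ functions $\chi_i\rho^{-k-a}1_E$ then gives $\int_E\rho^{-n-an/k}\le CP(E)^{n/k}$. Since $a<b<an/k$, these two bounds imply \eqref{eq:tails}. By H\"older's inequality they also imply $V(E)\le CP(E)^{b/a}$.
\end{proof}

\subsection{Nearly optimal sets}
We use the regularity theory of almost minimal boundaries \cite{Tam,Mag} in the following form. Suppose that, locally uniformly in $\Omega$ and for small $r$,
\begin{equation}\label{eq:almost}
\Per(E;B_r(x))\le\Per(F;B_r(x))+Cr^n\quad\text{whenever }E\triangle F\Subset B_r(x)\,.
\end{equation}
Then, after modifying $E$ on a null set, $\Omega\cap\partial E$ is the union of a $C^{1,1/2}$ hypersurface and a relatively closed singular set. The singular set is empty for $n\le7$ and has dimension at most $n-8$ otherwise. Locally, $\Per(E;B_r(x))\le Cr^k$. Every blow-up of $E$ at a boundary point is a perimeter minimizing cone, and the point is regular if one blow-up is a halfspace.

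By Lemma~\ref{lem:rough}, the infimum over admissible sets
$$
c_*=\inf_E\frac{P(E)}{(bV(E))^\vartheta}
$$
is positive. For $0<\epsilon<\vartheta$, define
$$
\mathcal F_\epsilon(E)=\log\frac{P(E)}{(bV(E))^\vartheta}+\epsilon\sqrt{1+(\log V(E))^2}\,.
$$

\begin{lem}\label{lem:exist}
The functional $\mathcal F_\epsilon$ has an admissible minimizer. Every minimizer $E$ has positive distance from $K$ and satisfies \eqref{eq:almost}. The regular part $\Sigma$ of $\partial E$ is smooth, and $H=\dv_\Sigma\nu$ satisfies
\begin{equation}\label{eq:EL}
\rho H+(k+a)\Theta=\Lambda\rho^{-\kappa}\,,\qquad\text{where }\Lambda=\vartheta'\,\frac{P(E)}{V(E)}\text{ and }|\vartheta'-\vartheta|\le\epsilon\,.
\end{equation}
As $\epsilon\to0$, the quotient $P(E)/(bV(E))^\vartheta$ tends to $c_*$.
\end{lem}

\begin{proof}
Along a minimizing sequence, $|\log V|$ and $P$ are bounded. A subsequence converges in $L^1_{\rm loc}(\Omega)$. The volumes converge by \eqref{eq:tails}, and $P$ is lower semicontinuous. Hence a minimizer $E$ exists. Comparing it with a fixed admissible set and letting $\epsilon\to0$ proves the last assertion.

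Minimality implies
\begin{equation}\label{eq:penal}
P(E)\le P(F)+C|V(E)-V(F)|
\end{equation}
whenever $|V(E)-V(F)|\le V(E)/2$. Taking $F=E\setminus B_r(x)$ gives $\Per(E;B_r(x))\le Cr^k$ locally. Freezing the weight in \eqref{eq:penal} then gives \eqref{eq:almost}. Under a variation with normal velocity $\phi$,
$$
\delta P=\int_\Sigma\rho^{-n-a}\bigl(\rho H+(k+a)\Theta\bigr)\phi\,,\qquad\delta V=\int_\Sigma\rho^{-n-b}\phi\,.
$$
Thus \eqref{eq:EL} holds weakly, and $\Sigma$ is smooth by elliptic regularity.

Finally, let $v(r)=V(E\cap\{d_\Omega<r\})$. For almost every small $r$, the integral of $\rho^{-k-a}$ over $E\cap\{d_\Omega=r\}$ is at most $Cr^{1+\kappa}v'(r)$. Using \eqref{eq:penal} with $F=E\setminus\{d_\Omega<r\}$, we obtain
$$
c_*(bv(r))^\vartheta\le P(E\cap\{d_\Omega<r\})\le Cr^{1+\kappa}v'(r)+Cv(r)\,.
$$
The last term can be absorbed for small $r$. If $v(r)>0$ for all $r>0$, it follows that $(v^{1-\vartheta})'\ge r^{-1-\kappa}/C$ near zero. This is impossible because $v$ is bounded. Hence $v$ vanishes near zero.
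\end{proof}

\section{An inequality on hypersurfaces}

The proof of Theorem~\ref{thm:D} rests on an integral whose value does not depend on its parameters. Put $c_k=\int_{-1}^1(1-z^2)^{k-1}\,dz$.

\begin{lem}\label{lem:integral}
For all $B>0$ and $y_0\in\R$,
\begin{equation}\label{eq:line}
\int_\R\frac{\bigl(B^2+y^2-(y-y_0)^2\bigr)_+^k}{(B^2+y^2)^{k+1/2}}\,dy=c_k\,.
\end{equation}
Moreover, $\int_{\R^{k+1}}(1+|\xi|^2)^{-k-1/2}\,d\xi=2^{-k}c_k\,\omega$.
\end{lem}

\begin{proof}
We may assume $y_0=B\tan\phi_0$ with $0\le\phi_0<\pi/2$. Substitute $y=B\tan(\phi_0+\phi)$, where $|\phi_0+\phi|<\pi/2$, and set
$$
z=\frac{y-y_0}{\sqrt{B^2+y^2}}=\frac{\sin\phi}{\cos\phi_0}\,.
$$
Then $|z|<1$ exactly when $|\phi|<\pi/2-\phi_0$. The left side of \eqref{eq:line} becomes the integral of $(1-z^2)^k\sec(\phi_0+\phi)$ over this symmetric interval. The even part of $\sec(\phi_0+\phi)$ is
$$
\frac{\cos\phi_0\cos\phi}{\cos^2\phi_0-\sin^2\phi}=\frac{1}{1-z^2}\,\frac{dz}{d\phi}\,,
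$$
which proves \eqref{eq:line}.

By the case $y_0=0$, the second integral equals $c_k\int_{\R^k}(1+|\xi'|^2)^{-k}\,d\xi'$. Stereographic projection shows that this is $2^{-k}c_k\omega$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
\emph{Step 1.} We may assume that $\Sigma$ is connected and $\zeta$ is smooth. Choose a compact connected domain $\Sigma_0\subset\Sigma$ with smooth, possibly empty, boundary whose interior contains the support of $\zeta$. For $\epsilon>0$, put
$$
w=\zeta^2+\epsilon\,,\qquad\Psi=g-\frac{|\nabla\log w|^2+H^2}{k^2g}\,.
$$
Since $|\nabla w|^2/w\le4|\nabla\zeta|^2$, assumption \eqref{eq:hypD} shows that $\int_{\Sigma_0}w\Psi$ stays above a positive constant as $\epsilon\to0$.

If $\partial\Sigma_0\ne\emptyset$, define $R$ by $\epsilon R\,\mathcal H^{k-1}(\partial\Sigma_0)=\frac k2\int_{\Sigma_0}w\Psi$. Then $R\to\infty$ as $\epsilon\to0$. By the choice of $R$, the equation
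$$
\dv_\Sigma(w\nabla\varphi)=\tfrac k2\,w\Psi\quad\text{in }\Sigma_0
$$
has a smooth solution with outward conormal derivative $R$. If $\partial\Sigma_0=\emptyset$, we set $R=\infty$ and solve the same equation after subtracting from $\Psi$ its $w$-weighted mean, which is positive. In both cases Young's inequality gives
\begin{equation}\label{eq:laplace}
\Delta_\Sigma\varphi\le\frac k2\Psi-\nabla\log w\cdot\nabla\varphi\le\frac k2\Bigl(gB^2-\frac{H^2}{k^2g}\Bigr)\,,\qquad B^2=1+|\nabla\varphi|^2\,.
\end{equation}

\emph{Step 2.} Let $\nu$ be the unit normal, so that $H=\operatorname{tr}\nabla\nu$. Define
$$
T\colon\Sigma_0\times\R\to\R^{k+1}\,,\qquad T(x,y)=\nabla\varphi(x)+y\nu(x)\,.
$$
Let $\mathcal A$ be the set where the symmetric form $\nabla^2\varphi+y\nabla\nu$ is nonnegative. If $|\xi|<R$, the function $\varphi(x)-\xi\cdot x$ attains its minimum over $\Sigma_0$ at an interior point $x$. With $y=\xi\cdot\nu(x)$, the first and second order conditions say that $T(x,y)=\xi$ and $(x,y)\in\mathcal A$. Hence $T(\mathcal A)$ contains $\{|\xi|<R\}$.

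The Jacobian of $T$ is $\det(\nabla^2\varphi+y\nabla\nu)$. On $\mathcal A$, the arithmetic--geometric mean inequality and \eqref{eq:laplace} bound it by
$$
\Bigl(\frac{\Delta_\Sigma\varphi+yH}{k}\Bigr)^k\le\Bigl(\frac g2\Bigr)^k\Bigl(B^2+y^2-\Bigl(y-\frac{H}{kg}\Bigr)^2\Bigr)_+^k\,.
$$
Also $1+|T|^2=B^2+y^2$. The area formula and \eqref{eq:line} therefore give
$$
\int_{|\xi|<R}\frac{d\xi}{(1+|\xi|^2)^{k+1/2}}\le2^{-k}c_k\int_\Sigma g^k\,.
$$
Let $\epsilon\to0$ and apply the second part of Lemma~\ref{lem:integral}.
\end{proof}

\section{Universal bounds via mean curvature}

In this section we assume \eqref{eq:rangeA} and set
$$
\mu=\frac ak\,,\qquad m=1+\mu\,,\qquad j=m+\frac{\mu-1}{k}\,,\qquad M=\frac{\mu}{\kappa}>1\,.
$$
Assumption \eqref{eq:rangeA} enters only through the next lemma.

\begin{lem}\label{lem:algebra}
For $|\Theta|\le1$ and $\tau>0$,
$$
j^2(1-\Theta^2)+(m\Theta-\mu\tau)^2\le\tau^{2M}+2(\mu+M)(1-\tau\Theta)\,.
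$$
\end{lem}

\begin{proof}
Put $\delta=M-\mu^2$. We claim that $\delta\ge0$ and $j^2\le m^2+\delta$. If $\mu\le1$, this follows from $M>1$ and $0<j\le m$. If $\mu>1$, then \eqref{eq:rangeA} gives $M\ge\mu^2(1+1/k)^2$, and so
$$
j^2-m^2=\frac{2(\mu^2-1)}{k}+\frac{(\mu-1)^2}{k^2}\le\mu^2\Bigl(\frac2k+\frac1{k^2}\Bigr)\le\delta\,.
$$
Next, expanding both sides shows that
$$
(m^2+\delta)(1-\Theta^2)+(m\Theta-\mu\tau)^2=1+M(\tau^2-1)+2(\mu+M)(1-\tau\Theta)-\delta(\Theta-\tau)^2\,.
$$
The lemma now follows from Bernoulli's inequality $1+M(\tau^2-1)\le\tau^{2M}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}(1)]
\emph{Step 1.} Let $K$, $L$ and $\rho$ be as in Section~\ref{sec:prelim}, and let $E$ minimize $\mathcal F_\epsilon$. Dilating $K$ and $E$ by a factor $t$ multiplies $P$, $V$ and $\Lambda$ by $t^{-a}$, $t^{-b}$ and $t^\kappa$, respectively. It preserves \eqref{eq:EL} and the quotient $P/(bV)^\vartheta$. We may therefore arrange that $\Lambda=a$. Writing $\tau=\rho^{-\kappa}$, we obtain from \eqref{eq:EL}
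\begin{equation}\label{eq:normalized}
\frac{\rho H}{k}=\mu\tau-m\Theta\quad\text{on }\Sigma\,,\qquad bV(E)=\frac{\vartheta'}{\vartheta}P(E)\,.
\end{equation}
The function $\tau$ is bounded on $\Sigma$. Inequality \eqref{eq:bulk} with $c=b$ gives
\begin{equation}\label{eq:mean}
\int_\Sigma\rho^{-k-a}\tau\Theta\ge\gamma P(E)\,,\qquad\gamma=J^{-2/L}(1-\epsilon/\vartheta)\,.
\end{equation}

\emph{Step 2.} Consider the finite integrals
$$
X=\int_\Sigma\rho^{-k-a}\Bigl(j^2|\nabla\rho|^2+\frac{\rho^2H^2}{k^2}\Bigr)\,,\qquad Y=\int_\Sigma\rho^{-k-a}\tau^{2M}\,.
$$
We have $|\nabla\rho|^2\le1-\Theta^2$. So Lemma~\ref{lem:algebra}, \eqref{eq:normalized} and \eqref{eq:mean} yield
$$
X\le Y+2(\mu+M)(1-\gamma)P(E)\,.
$$
By \eqref{eq:mean} and Jensen's inequality, $Y\ge\gamma^{2M}P(E)$. Consequently $X<t_\gamma^2Y$, where
$$
t_\gamma=\bigl(1+3(\mu+M)(1-\gamma)\gamma^{-2M}\bigr)^{1/2}\,.
$$

Now take $g=t_\gamma\rho^{-m}$ and $\zeta=\rho^{-kj/2}$. Since $kj=k+a+m-2$ and $\rho^{2-2m}=\tau^{2M}$, the left side of \eqref{eq:hypD} equals $X/t_\gamma$ and the right side equals $t_\gamma Y$. Thus \eqref{eq:hypD} holds, except that $\zeta$ need not have compact support.

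\emph{Step 3.} We replace $\zeta$ by $\chi\zeta$. As $\zeta^2/g$ is a multiple of $\rho^{2-k-a}$, it suffices to find compactly supported Lipschitz functions $0\le\chi\le1$ on $\Sigma$ which tend to one pointwise and satisfy
$$
\int_\Sigma\rho^{2-k-a}|\nabla\chi|^2\to0\,.
$$
The functions $\chi_i$ of Section~\ref{sec:prelim} satisfy the last condition because $P(E)<\infty$. This suffices if $\partial E$ has no singular points.

Otherwise, cover the singular points in the support of $\chi_i$ by finitely many balls $B_{r_l}(x_l)$, centered at singular points, with $\sum_l r_l^{k-2}$ as small as we wish. Multiply $\chi_i$ by $\min_l\min\{1,(|x-x_l|/r_l-1)_+\}$. By the local perimeter bound, the Dirichlet integral of this factor is at most $C_i\sum_lr_l^{k-2}$. This produces the required functions.

\emph{Step 4.} Since $km=k+a$, Theorem~\ref{thm:D} gives $t_\gamma^kP(E)\ge\omega$. By \eqref{eq:normalized},
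$$
\frac{P(E)}{(bV(E))^\vartheta}=\Bigl(\frac{\vartheta}{\vartheta'}\Bigr)^\vartheta P(E)^{1-\vartheta}\ge\Bigl(\frac{\vartheta}{\vartheta+\epsilon}\Bigr)^\vartheta\bigl(\omega\,t_\gamma^{-k}\bigr)^{1-\vartheta}\,.
$$
Letting $\epsilon\to0$, we find $c_*\ge(\omega\,t_\gamma^{-k})^{1-\vartheta}$ with $\gamma=J^{-2/L}$. As $L\to\infty$, we have $t_\gamma\to1$ and $\rho/d_\Omega\to1$ uniformly. This proves \eqref{eq:iso} when $\Omega$ has finite complement.

For general $\Omega$, choose increasing finite sets $K_i$ whose union is dense in $\Omega^c$. The distance to $K_i$ converges to $d_\Omega$ locally uniformly. Hence \eqref{eq:iso} passes to the limit for each $E\Subset\Omega$.
\end{proof}

\section{A complete picture in the punctured space}

We now prove Theorem~\ref{thm:C}(2). Here $K=\{0\}$ and $\rho=|x|$. Write $x=e^{-s}z$ with $(s,z)$ in the cylinder $\R\times\Sph^k$. With respect to the product metric,
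\begin{equation}\label{eq:cyl}
P(E)=\int_{\partial^*E}e^{as}\,,\qquad V(E)=\int_Ee^{bs}\,.
\end{equation}
The sets $\{s<s_0\}$ give equality in \eqref{eq:iso}. We call an admissible set \emph{optimal} if it attains $c_*$. By dilation invariance, the minimizers of $\mathcal F_\epsilon$ are exactly the optimal sets with $V=1$. So optimal sets exist, and they have the properties in Lemma~\ref{lem:exist} with $\vartheta'=\vartheta$. We must show that each of them has the form $\{s<s_0\}$.

\subsection{Reduction to a curve}
In the variable $r=e^{\kappa s}$,
$$
P(E)=\int r^{N-1}\Bigl|\Bigl(\partial_r1_E,\frac{\nabla_z1_E}{\kappa r}\Bigr)\Bigr|\,,\qquad bV(E)=N\int_Er^{N-1}\,dr\,dz\,,
$$
and \eqref{eq:FS} reads $\kappa^2\le k/(N-1)$. For fixed $N$, decreasing $\kappa$ does not decrease $P$ and does not change $bV$. It is therefore enough to prove the inequality and its equality case when
\begin{equation}\label{eq:threshold}
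a\kappa=k\,.
\end{equation}

Spherical symmetrization replaces each slice $E\cap\{s=\text{const}\}$ by a cap of the same area centered at a fixed pole. It preserves $V$. It does not increase the perimeter in any Borel union of spheres centered at the origin \cite{CPS}, so it does not increase $P$. Moreover, only $\{s<s_0\}$ has $\{s<s_0\}$ as its symmetrization. Hence we may assume that the optimal set $E$ is symmetrized.

The boundary of $E$ is then smooth in $\Omega$. Indeed, a singular point off the axis would generate a singular orbit of dimension $n-2$. A blow-up at a point of the axis is an axially symmetric minimizing cone, and for the same reason it is smooth off the axis. For $n\ge3$, the only circular cone with zero mean curvature is the hyperplane, so the blow-up is a halfspace. For $n=2$ there are no singular points to begin with.

Let $\theta\in[0,\pi]$ be the distance from the pole in $\Sph^k$. By Lemma~\ref{lem:exist}, $s$ has a finite maximum $s_0$ on $\overline E$. Since the slices are caps, the point $(s,\theta)=(s_0,0)$ lies on $\partial E$. Parametrize the generating curve starting at this point by arclength $t$, on the maximal interval $(0,\ell)$ where $0<\theta<\pi$:
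$$
\theta'=\cos\psi\,,\qquad s'=-\sin\psi\,,\qquad\psi(0)=0\,.
$$
The outward normal is $\cos\psi\,\partial_s+\sin\psi\,\partial_\theta$. As $1_E$ is nonincreasing in $\theta$, we have $\sin\psi\ge0$. Thus $0\le\psi\le\pi$, and $s$ is nonincreasing.

The principal curvatures in the cylinder are $h_1=\psi'$ and, with multiplicity $k-1$, $h_2=\sin\psi\cot\theta$. We keep this definition of $h_2$ when $k=1$. By \eqref{eq:cyl}, equation \eqref{eq:EL} takes the form
\begin{equation}\label{eq:ode}
h_1+(k-1)h_2+a\cos\psi=\Lambda e^{\kappa s}\,,\qquad\Lambda=\vartheta\,\frac{P(E)}{V(E)}>0\,.
\end{equation}
At $t=0$ this gives $\Lambda e^{\kappa s_0}-a=k\psi'(0)\ge0$.

Suppose that $\psi'(0)=0$. Then the slice $\{s=s_0\}$ satisfies the same prescribed mean curvature equation as $\partial E$ and touches it from one side. By the strong maximum principle, the slice is contained in $\partial E$. Hence $P(E)\ge P(\{s<s_0\})$, while $E\subset\{s<s_0\}$. Optimality forces $E=\{s<s_0\}$.

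It remains to rule out $\psi'(0)>0$.

\subsection{The difference of the principal curvatures}
Set
$$
W=h_1-h_2\,,\qquad A=e^{(k-1)\kappa s}\sin^k\theta\,.
$$

\begin{lem}\label{lem:identity}
Every solution of \eqref{eq:ode} satisfies
$$
(AW)'=A\sin\psi\,\bigl((a-k\kappa)\psi'+(k-a\kappa)\cos\psi\bigr)\,.
$$
\end{lem}

\begin{proof}
Direct differentiation gives $h_2'=W\cos\psi\cot\theta-\sin\psi\cos\psi$. By \eqref{eq:ode}, $W=\Lambda e^{\kappa s}-a\cos\psi-kh_2$. Therefore
$$
W'+kW\cos\psi\cot\theta=\sin\psi\,\bigl(-\kappa\Lambda e^{\kappa s}+ah_1+k\cos\psi\bigr)\,.
$$
Substituting $\Lambda e^{\kappa s}=kh_1-(k-1)W+a\cos\psi$, the right side becomes
$$
\sin\psi\,\bigl((k-1)\kappa W+(a-k\kappa)h_1+(k-a\kappa)\cos\psi\bigr)\,.
$$
Since $A'/A=k\cos\psi\cot\theta-(k-1)\kappa\sin\psi$, the identity follows.
\end{proof}

\begin{lem}\label{lem:positive}
Assume \eqref{eq:threshold} and $\psi'(0)>0$. Then there are $t_0\in(0,\ell)$ and $\delta>0$ such that $AW\ge\delta$ on $[t_0,\ell)$.
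\end{lem}

\begin{proof}
Put $c=a-k\kappa>0$. Lemma~\ref{lem:identity} reduces to
\begin{equation}\label{eq:AW}
(AW)'=cA\,\psi'\sin\psi\,.
\end{equation}
As $AW\to0$ when $t\to0$, it follows that $W>0$ for small $t>0$. Let $(0,T)$ be the maximal interval on which $W>0$ and $\psi<\pi/2$.

\emph{Step 1.} On $(0,T)$,
$$
\Bigl(\frac{\sin\psi}{\sin\theta}\Bigr)'=\frac{W\cos\psi}{\sin\theta}>0\,,
$$
and $\sin\psi/\sin\theta\to\psi'(0)>0$ as $t\to0$. Hence $\psi>0$ on $(0,T)$, and
$$
G=e^{(k-1)\kappa s}\Bigl(\frac{\sin\theta}{\sin\psi}\Bigr)^k
$$
is positive and bounded there, with $G'<0$. Let $\Phi(\psi)=\int_0^\psi\sin^{k+1}\phi\,d\phi$. Since $A=G\sin^k\psi$, equation \eqref{eq:AW} says that $(AW)'=cG\,(\Phi(\psi))'$. Thus
$$
Z=AW-cG\Phi(\psi)\qquad\text{satisfies}\qquad Z'=-cG'\Phi(\psi)>0\,,\quad Z(0+)=0\,.
$$
Fix $t_0\in(0,T)$ and put $\delta=Z(t_0)>0$. Then $AW\ge Z\ge\delta$ on $[t_0,T)$. If $T=\ell$, we are done.

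\emph{Step 2.} If $T<\ell$, then $W(T)>0$, and so $\psi(T)=\pi/2$. We claim that $\psi'>0$ at every point where $W>0$ and $\psi\ge\pi/2$. If $h_2\ge0$ at such a point, this holds because $\psi'=W+h_2$. If $h_2<0$, it follows from \eqref{eq:ode}.

By the claim and \eqref{eq:AW}, $\psi$ increases and $AW$ does not decrease for as long as $W>0$ and $\psi\ge\pi/2$. These two conditions therefore persist on all of $[T,\ell)$, and $AW\ge\delta$ there.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}(2)]
By the reductions above, it suffices to derive a contradiction from \eqref{eq:threshold} and $\psi'(0)>0$.

\emph{Case 1: $n\ge3$.} By \eqref{eq:ode}, $|W\sin\theta|\le\Lambda e^{\kappa s_0}+a+k$. Also
$$
AW=(e^{\kappa s}\sin\theta)^{k-1}\,W\sin\theta\,.
$$
Since $k\ge2$, Lemma~\ref{lem:positive} bounds $e^{\kappa s}\sin\theta$ away from zero on $[t_0,\ell)$. As $s\le s_0$, this part of the curve stays in a compact subset of the strip $\R\times(0,\pi)$.

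On the other hand, the curve is a component of a properly embedded one-dimensional submanifold of the strip. It is not a loop, since it starts on the axis. Both of its ends must therefore leave every compact subset of the strip. This is a contradiction.

\emph{Case 2: $n=2$.} If $s$ were bounded below along the curve, it would end at a smooth point of $\partial E$ on the axis. There $AW=\psi'\sin\theta-\sin\psi\cos\theta$ would vanish, contrary to Lemma~\ref{lem:positive}. So $s\to-\infty$.

By \eqref{eq:ode}, the quantity $e^{as}\cos\psi-\Lambda e^{bs}/b$ is constant, and hence it is zero. Dilate so that $s_0=0$. Then $\Lambda=b$, $\cos\psi=e^{\kappa s}$ and $\psi'=\kappa\cos\psi$. Put $x=a/\kappa=\kappa^{-2}>1$. The curve and its mirror image give
$$
P(E)\ge2\int_0^\ell e^{as}\,dt=2\sqrt x\int_0^{\pi/2}\cos^{x-1}\psi\,d\psi\,.
$$
Since $\Lambda=b$, we have $bV(E)=\vartheta P(E)$. Together with $c_*\le(2\pi)^{1-\vartheta}$, this gives
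$$
P(E)\le2\pi\vartheta^{\vartheta/(1-\vartheta)}=2\pi\Bigl(1+\frac1x\Bigr)^{-x}\,.
$$
These two bounds contradict Lemma~\ref{lem:gamma} in the appendix.
\end{proof}

\section{Proof of Theorem~\ref{thm:A} and Theorem~\ref{thm:B}}\label{sec:proof}

We return to the parameters \eqref{eq:param}, so that $b=q\sigma$. On $\R^n\setminus\{0\}$, with $r=|x|^{-\kappa}$ and $z=x/|x|$,
\begin{equation}\label{eq:polar}
\begin{aligned}
\int|Du|^p|x|^{p-n-p\sigma}\,dx&=\kappa^{p-1}\iint\Bigl(u_r^2+\frac{|\nabla_zu|^2}{\kappa^2r^2}\Bigr)^{p/2}r^{N-1}\,dr\,dz\,,\\
\int|u|^q|x|^{-n-q\sigma}\,dx&=\kappa^{-1}\iint|u|^qr^{N-1}\,dr\,dz\,.
\end{aligned}
\end{equation}
Here $N>p$ and $q=Np/(N-p)$. Bliss's inequality \cite{Bli} (see also \cite{Tal}) states that every locally absolutely continuous $f\ge0$ on $(0,\infty)$ which vanishes at infinity satisfies
$$
\int_0^\infty|f'|^pr^{N-1}\,dr\ge N\Bigl(\frac{N-p}{p-1}\Bigr)^{p-1}\biggl(\frac{\Gamma(\frac Np)\Gamma(N+1-\frac Np)}{\Gamma(N+1)}\biggr)^{p/N}\Bigl(\int_0^\infty f^qr^{N-1}\,dr\Bigr)^{p/q}.
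$$
Equality with finite integrals holds exactly for multiples and dilates of
$$
f_0(r)=\bigl(1+r^{p/(p-1)}\bigr)^{1-N/p}\,.
$$
By \eqref{eq:polar}, the radial constant is $S$ and it is attained by $U$. Since $\int U^p|x|^{-n-p\sigma}\,dx<\infty$, the functions $\chi_iU$ converge to $U$ in energy. Thus
\begin{equation}\label{eq:upper}
\lambda_{p,q,\sigma}(\R^n\setminus\{0\})\le S\,.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
We use the rearrangement argument of \cite{Tal}. Let $u\in C_c^\infty(\Omega)$, $E_t=\{|u|>t\}$ and $v(t)=V_{d_\Omega}(E_t)$. For almost every $t\in(0,\sup|u|)$, Theorem~\ref{thm:C}(1), the coarea formula and H\"older's inequality give
\begin{equation}\label{eq:PS}
\bigl(\omega^{1-\vartheta}(bv(t))^\vartheta\bigr)^p\le P_{d_\Omega}(E_t)^p\le(-v'(t))^{p-1}\int_{\partial^*E_t}|Du|^{p-1}d_\Omega^{\,p-n-p\sigma}\,.
\end{equation}
The weights match because $(p-1)(n+b)+n+p\sigma-p=p(k+a)$.

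Let $u^\star$ be the radial nondecreasing function on $\R^n\setminus\{0\}$ with $V_{|x|}(\{u^\star>t\})=v(t)$. By \eqref{eq:PS}, $v'<0$ almost everywhere, so the profile of $u^\star$ is locally absolutely continuous. For $u^\star$ in the punctured space, both inequalities in \eqref{eq:PS} are equalities. Integrating in $t$ and applying Bliss's inequality, we get
$$
\int_\Omega|Du|^pd_\Omega^{\,p-n-p\sigma}\ge\int|Du^\star|^p|x|^{p-n-p\sigma}\ge S\Bigl(\int\frac{(u^\star)^q}{|x|^{n+b}}\Bigr)^{p/q}=S\Bigl(\int_\Omega\frac{|u|^q}{d_\Omega^{\,n+b}}\Bigr)^{p/q}.
$$
Together with \eqref{eq:upper}, this proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Assume \eqref{eq:FS}. The preceding proof, with Theorem~\ref{thm:C}(2) in place of Theorem~\ref{thm:C}(1), shows that $\lambda_{p,q,\sigma}(\R^n\setminus\{0\})=S$. The argument also applies to an extremal $u$, because almost all of its nontrivial superlevel sets are admissible. The first inequality in \eqref{eq:PS} must then be an equality for almost every $t$. Hence $|u|=u^\star$, and the equality case of Bliss's inequality gives $|u(x)|=cU(tx)$. As $U$ is positive and $\R^n\setminus\{0\}$ is connected, $u$ has constant sign.

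Now assume $a\kappa>k$, that is, $k/\kappa^2<N-1$. The function $f=f_0$ solves
$$
-r^{1-N}\bigl(r^{N-1}|f'|^{p-2}f'\bigr)'=c_0f^{q-1}
$$
for some $c_0>0$. Differentiating gives
\begin{equation}\label{eq:lin}
-(p-1)r^{1-N}\bigl(r^{N-1}|f'|^{p-2}f''\bigr)'+\frac{N-1}{r^2}|f'|^{p-2}f'=(q-1)c_0f^{q-2}f'\,.
\end{equation}
Consider $f(r)+\epsilon\phi(r)z_1$ with $\phi\in C_c^\infty(0,\infty)$. Both integrals in \eqref{eq:polar} have zero first derivative at $\epsilon=0$. The second derivative of the quotient in \eqref{eq:main} is a positive multiple of
$$
\int_0^\infty\Bigl(|f'|^{p-2}\Bigl((p-1)\phi'^2+\frac{k\phi^2}{\kappa^2r^2}\Bigr)-(q-1)c_0f^{q-2}\phi^2\Bigr)r^{N-1}\,dr\,.
$$
For $\phi=\chi f'$ with $\chi\in C_c^\infty(0,\infty)$, equation \eqref{eq:lin} turns this into
$$
\int_0^\infty|f'|^p\Bigl((p-1)r^2\chi'^2+\Bigl(\frac{k}{\kappa^2}-(N-1)\Bigr)\chi^2\Bigr)r^{N-3}\,dr\,.
$$
The integral $\int_0^\infty|f'|^pr^{N-3}\,dr$ is finite. So the expression is negative when $\chi$ is a cutoff with $|r\chi'|\le C$ which equals one on $[1/i,i]$, with $i$ large. Hence $\lambda_{p,q,\sigma}(\R^n\setminus\{0\})<S$.
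\end{proof}

\section{Examples}

\begin{ex}
Suppose that $\Omega^c$ is compact or has an isolated point. Blowing down, or blowing up at that point, produces dilates of $\Omega$ whose distance functions converge locally uniformly to $|x|$. Testing with functions in $C_c^\infty(\R^n\setminus\{0\})$ shows that $\lambda_{p,q,\sigma}(\Omega)\le S$. Under \eqref{eq:rangeA}, every such set therefore has best constant exactly $S$.
\end{ex}

\begin{ex}
Let $n=3$, $p=4$ and $\sigma=1/4$. For $q=8$, Theorem~\ref{thm:A} says that in every open $\Omega\subsetneq\R^3$,
$$
\frac4{27}\sqrt{\frac{\pi}{14}}\,\biggl(\int_\Omega\frac{u^8}{d_\Omega^5}\,dx\biggr)^{1/2}\le\int_\Omega|Du|^4\,dx\,.
$$
Equality holds in $\R^3\setminus\{0\}$ for $U(x)=|x|^{1/3}/(1+|x|^{1/3})$. With these values of $n$, $p$ and $\sigma$, Theorem~\ref{thm:A} covers $4<q\le10.4$. The radial function is optimal in the punctured space exactly when $q\le44/3$.
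\end{ex}

\section{Open problems}

Theorem~\ref{thm:B} is complete, but Theorem~\ref{thm:A} stops short of the threshold \eqref{eq:FS}. Two questions remain.

\medskip
\noindent\emph{Open problem 1.} Does Theorem~\ref{thm:A} hold whenever $a\kappa\le n-1$?

\medskip
\noindent\emph{Open problem 2.} Let $p>n$ and $\sigma=1-n/p$. Does the punctured space minimize $\lambda_{p,q,\sigma}$ for every $q\in(p,\infty)$?

\medskip
\noindent\emph{Remark on open problem 1.} The bound on $a\kappa$ in \eqref{eq:rangeA} is smaller than the threshold by the factor $(1-1/n)^2$. The proof uses only $M-\mu^2\ge\max\{0,j^2-m^2\}$, whereas \eqref{eq:FS} is the condition $M-\mu^2\ge0$.

\medskip
\noindent\emph{Remark on open problem 2.} The corresponding statement for $q=\infty$ is true by \cite{HLL}. Beyond the threshold \eqref{eq:FS}, radial functions are not optimal, so an argument by radial rearrangement cannot work.

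\appendix
\section{An elementary inequality}

\begin{lem}\label{lem:gamma}
For $x>1$,
$$
\sqrt x\,\Bigl(1+\frac1x\Bigr)^x\int_0^{\pi/2}\cos^{x-1}\psi\,d\psi>\pi\,.
$$
\end{lem}

\begin{proof}
Let $F(x)$ be the logarithm of the left side, so that $F(1)=\log\pi$. The integral equals $\sqrt\pi\,\Gamma(\frac x2)/(2\Gamma(\frac{x+1}2))$. Its logarithmic derivative is $-\int_0^\infty e^{-xt}(1+e^{-t})^{-1}\,dt$. Hence
$$
F'(x)=\frac1{2x}+\log\Bigl(1+\frac1x\Bigr)-\frac1{x+1}-\int_0^\infty\frac{e^{-xt}}{1+e^{-t}}\,dt=\int_0^\infty\frac{e^{-xt}\,Q(t)}{2te^t(e^t+1)}\,dt\,,
$$
where
$$
Q(t)=(2-t)e^{2t}-te^t-2-2t=\sum_{i\ge2}\bigl((4-i)2^{i-1}-i\bigr)\frac{t^i}{i!}\,.
$$
The first expression for $F'$ gives $F'(1)=0$.

The coefficients of $Q$ are positive for $i=2,3$ and negative for $i\ge4$. So $Q(t)/t^3$ decreases from $+\infty$ to $-\infty$, and $Q$ changes sign exactly once, at some $t_*>0$. Since $(t_*-t)Q(t)>0$ for $t\neq t_*$, the function $e^{xt_*}F'(x)$ is strictly increasing. Thus $F'(x)>0$ for $x>1$.
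\end{proof}

\end{document}
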